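\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,longtable}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Curved and strained flame fronts]{On the propagation of a curved and strained flame front in a planar periodic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B27, 80A25; Secondary 35D40, 53E10, 37D20.}
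\keywords{G-equation, flame stretch, curvature, strain, effective burning velocity, quenching, homogenization, unsteady flows}

\begin{abstract}
We study the G-equation of turbulent combustion with the complete Markstein law. The local burning speed depends both on the curvature of the front and on the strain rate of the flow, and it is cut off at zero. For incompressible, spatially periodic planar flows of any intensity, steady or not, we show that an initially flat front keeps a bounded width and advances through the fluid at a positive mean speed. When the flow is steady or periodic in time, we deduce that an effective burning velocity exists and that the equation homogenizes. Without the curvature term, this is known to be false already for the cellular flow.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We deal with a premixed flame carried by a prescribed planar flow $V=V(x,t)$. The burnt gas fills $\{G<0\}$ and the fresh gas fills $\{G>0\}$. The front has unit normal $\nu=DG/|DG|$ and curvature $\kappa=\Div\nu$, and it moves through the fluid with a normal speed $s$. This gives the \emph{G-equation}
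\begin{equation}\label{G}
\begin{cases}
G_t+V\cdot DG+s\,|DG|=0, & x\in\R^2,\ t>0,\\[1ex]
s=\left(1-d\,\kappa+m\,\nu\cdot DV\nu\right)_+.
\end{cases}
\end{equation}
The constants $d>0$ and $m>0$ are the \emph{Markstein lengths} for curvature and for strain. They are often taken equal. The positive part prevents burnt gas from becoming fresh again. See \cite{MM82,Pet00,XYR24} for the physical background.

We make the following assumptions on the flow:
\begin{enumerate}[label={\rm (A\arabic*)}]
\item\label{A1} The field $V:\R^2\times\R\to\R^2$ is $\Z^2$-periodic in $x$ and $\Div V=0$.
\item\label{A2} Both $V$ and its spatial gradient $DV$ are bounded and uniformly continuous, and $DV$ is Lipschitz in $x$, uniformly in $t$.
\end{enumerate}
When an asymptotic speed is needed, we also assume:
\begin{enumerate}[label={\rm (A\arabic*)},resume]
\item\label{A3} The field $V$ is periodic in $t$, with some period $T_0>0$.
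\end{enumerate}
Steady flows are included, and so are time-periodic flows with chaotic trajectories. We stress that nothing is assumed to be small. The speed $s$ may thus vanish even on a flat piece of front, which is then \emph{locally quenched} by the strain. The equation is neither coercive nor convex, and its second order term is switched off wherever $s=0$.

The basic question is whether the solution $G^p$ with $G^p(x,0)=p\cdot x$ has an \emph{effective burning velocity}, that is, whether $-G^p(x,t)/t$ tends to a constant $\overline H(p)$. Here is what is known. For $d=m=0$ the answer is positive \cite{CNS11,XY10}. For curvature alone, Gao, Long, Xin and Yu \cite{GLXY24} gave a positive answer for the steady cellular flow, by a game analysis based on its streamlines, and discussed other steady planar flows. In dimension three the answer can be negative \cite{MMTXY}. For strain alone, Caprio \cite{Cap26} recently showed that the answer is negative for the cellular flow in a range of intensities. The oscillation of $G^p-p\cdot x$ then grows linearly in time. Without the cutoff, strain can stop the front, as proved in \cite{XY14} for $d=0$ and observed numerically in \cite{LXY13} for $d>0$. Computations for unsteady flows are in \cite{LX21}.

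The lack of an existence theory in the presence of curvature and strain was pointed out in \cite{LXY13}. The survey \cite[Section 1.1]{XYR24} presents \eqref{G} as the general model and then treats its two corrections separately. Leaving aside shear flows, for which the problem is one-dimensional, we know of no existence result for \eqref{G} in the regime of local quenching, even for the cellular flow.

Our first aim is to settle this question in the plane. Under \ref{A1}--\ref{A2} alone, we will show that
\[
\sup_{t\ge0}\ \osc_{x\in\R^2}\left(G^p(x,t)-p\cdot x\right)\le C\,|p|
\]
and that the front advances through the fluid at a positive mean speed. Under \ref{A3} this gives
\[
\left|G^p(x,t)-p\cdot x+\overline H(p)\,t\right|\le C\,|p|\qquad\text{for all $x\in\R^2$ and $t\ge0$.}
\]
Hence any positive amount of curvature restores the effective burning velocity that strain destroys, and no flow in our class quenches the flame globally. Our second aim is the homogenization of \eqref{G} for general initial data.

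Our approach resembles an idea used by Alibaud and Namah \cite[Lemmas 5 and 6]{AN} for flames in striated solids, where the Arrhenius rate has no positive lower bound either. The curvature is the derivative of the tangent angle, so it disappears when the front's equation is integrated over one period. The mean speed then equals the total burning rate, and this bounds the front without any lower bound on the local speed. Our fronts are not graphs, and the strain term does not disappear upon integration. Nevertheless we prove that the total burning rate controls the width of the front (Proposition \ref{master}). Two further arguments are needed.

First, we integrate over the part of the front that is seen from a small distance $r$. Up to the burning rate, the total curvature of this part is nonpositive. A front that burns little is therefore stretched on average, and by incompressibility it attracts the nearby fresh gas. As a result, the fresh gas inside a wide front lies mostly in thin filaments. Second, a thin filament can survive without branching only if it is stretched at every point. We show that no material line is so stretched for a long time. The filaments must then branch, and each branching forces one more dead end, where burning or attraction takes place.

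Several ingredients have a history. The expression of the flame speed as a volume average goes back to \cite{KAW88} and is used in \cite{CNS11}. The connectedness of the burnt region is central in the work of Caffarelli and Monneau \cite{CM14} on forced curvature flow. Lemma \ref{pocket} is an integral version of the Pestov--Ionin theorem \cite{PI59}, whose one-sided form is in \cite{AAT20}. Our description of parallel curves follows Hartman \cite{Har64}. A rigidity theorem for barriers in \cite{Cap26} is a first order relative of the attraction estimate. Branch points are counted as in Burton and Keane \cite{BK89}. Finally, Proposition \ref{slack} is akin to the fact that no Anosov map of $\T^2$ is isotopic to the identity \cite{Fra70}, and its last step is a comparison of length and area in the manner of \cite{BBI04}.

Section \ref{sec-prelim} reduces the problem to a family of smooth fronts on a cylinder. Section \ref{sec-lines} concerns the flow alone, and Section \ref{sec-frozen} concerns a front at a fixed time. They are combined in Section \ref{sec-existence}, which contains the main results, Theorems \ref{thm-width} and \ref{thm-speed}. Homogenization is treated in Section \ref{sec-homog}, see Theorem \ref{thm-homog}, and Section \ref{sec-concl} gives an example and some open problems. Two routine proofs and a list of symbols are placed in the appendices.

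\section{Preliminaries: Notations and first results}\label{sec-prelim}

Assumptions \ref{A1}--\ref{A2} are always in force. The letters $C$ and $c$ denote positive constants that depend only on $V$, $d$ and $m$. The mean of a function $f$ over $\T^2=\R^2/\Z^2$ is $\overline f$. We set
\[
M:=1+m\|DV\|_\infty,\qquad C_0:=M+\|V\|_\infty.
\]
Since $DV$ has zero trace, for every unit vector $\nu$ we have
\begin{equation}\label{a}
a(x,t,\nu):=1+m\,\nu\cdot DV\nu=1-m\,\nu^\perp\cdot DV\nu^\perp\in[-M,M].
\end{equation}
Thus $s=(a-d\kappa)_+$. The flow map of $V$ from time $t$ to time $t'$ is $\Phi_{t,t'}$. It preserves area, commutes with integer translations, and moves points by at most $C_0|t'-t|$.

\subsection{Well-posedness}

Equation \eqref{G} is understood in the viscosity sense \cite{CIL92}. It reads $G_t+V\cdot DG+f(x,t,DG,D^2G)=0$, where
\[
f(x,t,\xi,X):=\left(a(x,t,\nu)\,|\xi|-d\,\nu^\perp\cdot X\nu^\perp\right)_+,\qquad\nu=\xi/|\xi|.
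\]
We put $f=0$ at $\xi=0$, which makes $f$ lower semicontinuous. Supersolutions are tested with the upper envelope of $f$, which vanishes at $(\xi,X)=(0,0)$. The operator is degenerate elliptic and is Lipschitz in $x$ with constant $C|\xi|$. The comparison principle of \cite{GGIS91} therefore applies. With Perron's method and half-relaxed limits it gives the following standard result.

\begin{theorem}\label{wp}
Let $G_0$ be uniformly continuous. In the class of functions with at most linear growth:
\begin{enumerate}[label={\rm (\roman*)}]
\item Equation \eqref{G} has a unique continuous solution with initial value $G_0$.
\item A subsolution that is initially below $G_0$ stays below any supersolution that is initially above $G_0$.
\item If equi-Lipschitz initial values converge locally uniformly and the parameters $(d,m)$ converge, then the solutions converge locally uniformly.
\end{enumerate}
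\end{theorem}

By uniqueness, $G^p$ is positively homogeneous in $p$ and $w:=G^p-p\cdot x$ is periodic in $x$. Unless stated otherwise we take $|p|=1$ and write $G=G^p$. The \emph{width} of the front is
\[
h(t):=w_{\max}(t)-w_{\min}(t),
\]
where the extrema are taken in $x$. Comparison with affine functions gives
\begin{equation}\label{lip}
w_{\max}(t')\le w_{\max}(t)+C_0(t'-t),\qquad w_{\min}(t')\ge w_{\min}(t)-C_0(t'-t)
\end{equation}
for $0\le t\le t'$.

\subsection{The burning balance}

The amount of gas burnt between the times $t_0$ and $t_1$ is measured by
\[
\cB(t_0,t_1):=\overline w(t_0)-\overline w(t_1)-\int_{t_0}^{t_1}\overline V(t)\cdot p\dif t.
\]
For a smooth solution, integrating \eqref{G} over a period gives $\cB=\iint s\,|DG|$. The next lemma is a substitute for this identity. It is proved in Appendix \ref{app-smooth}.

\begin{lemma}\label{smooth}
Let $0<t_0<t_1$ and $\zeta>0$. There is a smooth function $g$ on $\R^2\times[t_0,t_1]$ such that $g-p\cdot x$ is periodic in $x$, $|g-G|\le\zeta$, $g_t+V\cdot Dg\le0$, and
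\[
\int_{t_0}^{t_1}\!\!\int_{\T^2}f(x,t,Dg,D^2g)\dif x\dif t\le\cB(t_0,t_1)+\zeta.
\]
In particular, $G$ is nonincreasing along the trajectories of $V$.
\end{lemma}

\subsection{Smooth fronts on a cylinder}

Suppose that $p$ is \emph{rational}, that is, orthogonal to a primitive vector $\omega\in\Z^2$. Then $G$, $g$ and $\Phi$ are defined on the flat cylinder
\[
\cC:=\R^2/\Z\omega,\qquad\text{of circumference }W:=|\omega|\ge1.
\]
Its lower and upper ends correspond to $p\cdot x\to-\infty$ and $p\cdot x\to+\infty$. Its open balls of radius $1/2$ are Euclidean discs. No constant will depend on $\omega$.

\begin{definition}
An open set $U\subset\cC$ is \emph{admissible} if it is a connected smooth domain that contains a neighborhood of the lower end and misses a neighborhood of the upper end. On $\partial U$, the quantities $\kappa$ and $s$ are computed with the outward normal $\nu$.
\end{definition}

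\begin{lemma}\label{fronts}
Let $p$ be rational and $0<t_0<t_1$. There are open sets $U_t\subset\cC$, $t\in[t_0,t_1]$, and a measurable function $\beta\ge0$ such that:
\begin{enumerate}[label={\rm (\roman*)}]
\item\label{f1} $\{G(\cdot,t)<-1\}\subset U_t\subset\{G(\cdot,t)<2\}$;
\item\label{f2} $\Phi_{t,t'}(U_t)\subset U_{t'}$ for $t\le t'$;
\item\label{f3} for almost every $t$, the set $U_t$ is admissible and $\int_{\partial U_t}s\le\beta(t)$;
\item\label{f4} $\int_{t_0}^{t_1}\beta\le W\left(\cB(t_0,t_1)+1\right)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\{G(\cdot,t)<-1\}$ is connected. Otherwise it has a bounded component $O$, and $G(\cdot,t)=-1$ on $\partial O$. Let $O_\tau:=\Phi_{t,\tau}(O)$ for $0\le\tau\le t$. By Lemma \ref{smooth}, $G(\cdot,\tau)\ge-1$ on $\partial O_\tau$. Since $p\cdot x$ has no local minimum, $G(\cdot,0)\ge-1$ on $O_0$. For small $\zeta>0$, the function $G(x,\tau)+\zeta/(t-\tau)$ thus has a minimum inside the tube $\{x\in O_\tau,\ 0<\tau<t\}$. The supersolution inequality there reads $-\zeta/(t-\tau)^2\ge0$, which is absurd.

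Now take $g$ from Lemma \ref{smooth} with $\zeta=1$. A generator of $\Z^2/\Z\omega$ shifts $g$ by $1/W$, so $\{0\le g(\cdot,t)<1/W\}\subset\cC$ is a fundamental domain for $\T^2$. By the coarea formula,
\[
\int_0^{1/W}\!\!\int_{t_0}^{t_1}\Big(\int_{\{g(\cdot,t)=\alpha\}}s\Big)\dif t\dif\alpha\le\cB(t_0,t_1)+1.
\]
By the theorems of Sard and Fubini, we can choose $\alpha\in(0,1/W)$ that is a regular value of $g(\cdot,t)$ for almost every $t$, and such that $\beta(t):=\int_{\{g(\cdot,t)=\alpha\}}s$ satisfies \ref{f4}. Let $U_t$ be the component of $\{g(\cdot,t)<\alpha\}$ that contains the connected set $\{G(\cdot,t)<-1\}$. Then \ref{f1} and \ref{f3} hold. The set $\Phi_{t,t'}(U_t)$ is connected, contains a neighborhood of the lower end, and lies in $\{g(\cdot,t')<\alpha\}$. This gives \ref{f2}.
\end{proof}

\section{Stretching of material lines}\label{sec-lines}

We show here that the flow cannot stretch a material line at all of its points for a long time. Put $\lambda:=1/(4m)$. Fix $0<b\le\min\{1,d\}/100$ so small that $b\Lip(DV)\le\lambda/2$ and that
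\begin{equation}\label{b}
a(x,t,\nu)\ge\tfrac34,\quad|x'-x|\le20b,\quad|\nu'-\nu|\le\tfrac{20b}{d}\quad\Longrightarrow\quad a(x',t,\nu')\ge\tfrac12.
\end{equation}
A \emph{path} is a continuous map defined on a compact interval, and an \emph{arc} is an injective path. The \emph{chord} of a path is the vector that joins its endpoints.

\begin{definition}
A path from $x$ to $y$ is \emph{$\delta$-slack} at time $t$ if its diameter is at most $b$, if $|y-x|\ge\delta$, and if
\[
\left(V(y,t)-V(x,t)\right)\cdot(y-x)\le\lambda\,|y-x|^2.
\]
A path in $\cC$ is $\delta$-slack if its lifts to $\R^2$ are.
\end{definition}

\begin{proposition}\label{slack}
There is $\delta\in(0,b]$ with the following property, where $T:=1/\delta$. For every $t_0$ and every path $\gamma$ in $\R^2$ of diameter at least $1$, the times $t\in[t_0,t_0+T]$ at which $\Phi_{t_0,t}\circ\gamma$ has a $\delta$-slack subpath form a closed set of measure at least $\delta$.
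\end{proposition}

We first prove a qualitative version. An arc is \emph{short} if its diameter is less than $b$.

\begin{lemma}\label{noarc}
There is no arc $\Sigma_0$ such that, for all $t\ge0$, the endpoints $x,y$ of every short subarc of $\Sigma_t:=\Phi_{0,t}(\Sigma_0)$ satisfy
\begin{equation}\label{exp}
\left(V(y,t)-V(x,t)\right)\cdot(y-x)\ge\lambda\,|y-x|^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there is one. Its integer translates have the same property. By a \emph{piece} we mean a subarc of one of the translates of $\Sigma_t$.

\medskip
{\bf 1.} {\it Growth.} While a material subarc is short, the chords of all its subarcs grow at rate at least $\lambda$, so its diameter increases. Hence a subarc that is short at time $t$ was short at all earlier times, and its chord at time $t-u$ was at most $e^{-\lambda u}$ times as long. Cutting $\Sigma_t$ into short subarcs, we get
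\begin{equation}\label{growth}
\operatorname{length}(\Sigma_t)\ge c_1e^{\lambda t}\quad\text{and}\quad\operatorname{diam}\Sigma_t\ge c_1
\end{equation}
for some $c_1\in(0,b)$. In this proof, constants may depend on $c_1$.

\medskip
{\bf 2.} {\it Alignment.} Fix a small angle $\alpha\in(0,1/100)$. We claim that there are $u>0$ and $r_1\in(0,b/20)$ such that, for $t\ge u$, the chords of any two pieces lying in a ball $B(x_0,10r_1)$ make an angle at most $\alpha$, as lines. Indeed, let $A:=D\Phi_{t,t-u}(x_0)$. By Step 1 and Taylor's formula, the unit vectors $e,e'$ of these chords satisfy
\[
|Ae|,\ |Ae'|\le e^{-\lambda u}+C_ur_1.
\]
Since $\det A=1$, we have $|e\wedge e'|\le(e^{-\lambda u}+C_ur_1)^2$. It suffices to take $u$ large and then $r_1$ small.

\medskip
{\bf 3.} {\it Density.} Let $\varrho(x,t):=\dist(x,\Sigma_t+\Z^2)$. We claim that $\max\varrho(\cdot,t)<r_1$ for some arbitrarily large $t$.

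Let $t\ge u$ and $0<\varrho(x,t)<r$, where $r<r_1/2$ is small. Let $y$ be a nearest point and $n:=(x-y)/|x-y|$. Assume that $y$ is not an endpoint of its translate of $\Sigma_t$. Let $e$ be a limit of directions of chords of pieces that start at $y$ and shrink to $y$. Then $e\cdot DV(y,t)e\ge\lambda$ by \eqref{exp}. By Step 2, the projection on $e$ is strictly monotone along the arc near $y$. The arc thus leaves $y$ within an angle $\alpha$ of $e$ on one side, and of $-e$ on the other. As $y$ is a nearest point, $|n\cdot e|\le\alpha$. Since $DV$ has zero trace, $n\cdot DV(y,t)n\le-\lambda+C\alpha$. If $\alpha$ and $r$ are small enough, we obtain
\[
\left(V(x,t)-V(y,t)\right)\cdot n\le-\tfrac\lambda2\,\varrho(x,t).
\]
The function $\varrho$ is Lipschitz along trajectories, and the left side bounds its derivative from above. The points $x$ that we excluded lie within $r$ of one of two points of $\T^2$, and there this derivative is at most $Cr$. Since the flow preserves area, $I(t):=\int_{\T^2}\min\{\varrho,r\}$ satisfies
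\[
I'(t)\le-\frac\lambda2\int_{\{\varrho<r\}}\varrho+Cr^3\qquad\text{for almost every }t\ge u.
\]
Suppose that $\max\varrho(\cdot,t)\ge r_1$, and let $r/2<r'<r$. In $\T^2$, the set $\{\varrho>r'\}$ has area at least $\pi r_1^2/4$, and $\{\varrho<r'\}$ has area at least $c_1r$ by \eqref{growth}. For small $r$, the isoperimetric inequality on $\T^2$ bounds the perimeter of the latter set from below by $c\sqrt r$. The coarea formula then gives $\int_{\{\varrho<r\}}\varrho\ge c\,r^{5/2}$. For a fixed small $r$, we conclude that $I'$ is less than a negative constant at almost all such times. Since $I\ge0$, the claim follows.

\medskip
{\bf 4.} {\it Length and area.} Take $t\ge u$ as in Step 3. Every ball of radius $2r_1$ contains a piece. Cover the plane by a locally finite family of balls $B(x_i,r_1)$, and let $e_i\in\mathbb C$ be the unit vector of the chord of a piece in $B(x_i,2r_1)$. Averaging the numbers $e_i^2$ with a subordinate partition of unity defines a continuous line field. On $\R^2$ it is spanned by a continuous unit vector field $E$. By Step 2, the chord of every piece in $B(x,10r_1)$ is within an angle $\alpha$ of $\pm E(x)$. In particular, $E$ stays within $2\alpha$ of $E(x_0)$ on any ball $B(x_0,2r_1)$.

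Let $J\subset B(x_0,r_1)$ be a closed segment orthogonal to $E(x_0)$. We claim that $\Sigma_t$ meets $J$ at most once. The intersections are isolated along $\Sigma_t$. If there are two, a subarc between consecutive intersections and a part of $J$ form a Jordan curve $\chi:\R/\Z\to\R^2$. By Hopf's theorem on the rotation of chords \cite{Hop35}, the loop $v\mapsto\chi(v+\tau)-\chi(v)$ winds $\pm1$ times around the origin, for any small $\tau>0$. Orient $\chi$ so that, on the subarc, these chords are within $\alpha$ of $E(\chi(v))$. On $J$ they are almost orthogonal to $E(\chi(v))$. Near the two junctions they are sums of one vector of each kind. They never point in the direction $-E(\chi(v))$, so their winding number is that of $E\circ\chi$. This number is zero, which proves the claim.

The components of $\Sigma_t\cap B(x_0,r_1)$ are therefore graphs of slope at most $1$ over disjoint intervals of the axis $\R E(x_0)$. Their total length is at most $4r_1$. Since $\Sigma_t$ lies in a ball of radius $O(1+t)$, its length is $O((1+t)^2)$ along the times of Step 3. This contradicts \eqref{growth}.
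\end{proof}

\begin{proof}[Proof of Proposition \ref{slack}]
The set of times is closed by compactness of the parameter interval. Suppose that the rest of the statement fails for $\delta_j=2^{-j}$ and all large $j$, with times $t_j$ and paths $\gamma_j$. Replace $\gamma_j$ by a subpath of diameter $b/2$, and translate it into a fixed bounded set by an integer vector. Along a subsequence, the fields $V_j:=V(\cdot,t_j+\cdot)$ and their flows $\Phi^j$ converge locally uniformly, and the images of $\gamma_j$ converge in the Hausdorff distance to a continuum $\Sigma$ of diameter $b/2$. We denote the limiting field and its flow by $V$ and $\Phi$ again. This field satisfies \ref{A1}--\ref{A2} with the same bounds, so Lemma \ref{noarc} applies to it.

By the Borel--Cantelli lemma, almost every $t>0$ is \emph{good}, in the sense that $\Phi^j_{0,t}\circ\gamma_j$ has no $\delta_j$-slack subpath for large $j$. Take a good $t_*$ so small that $\Sigma_*:=\Phi_{0,t_*}(\Sigma)$ has diameter less than $b$. In the limit, \eqref{exp} holds at time $t_*$ for all $x,y\in\Sigma_*$. There is a unit vector $e$ with $e\cdot DVe\le0$ at some point of $\Sigma_*$. Then $e\cdot DVe\le\lambda/2$ on the convex hull of $\Sigma_*$, so no line parallel to $e$ meets $\Sigma_*$ twice. Hence $\Sigma_*$ is the graph of a continuous function over a nontrivial interval of $\R e^\perp$.

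Consider the subarc of $\Sigma_*$ above a compact interval in the interior of that one. For large $j$, the path $\Phi^j_{0,t_*}\circ\gamma_j$ has a subpath that crosses the corresponding strip and stays in it. These subpaths accumulate only on the subarc, and their endpoints converge to its endpoints. Therefore \eqref{exp} holds for the image of the subarc at every good time $t\ge t_*$ at which this image is short. By continuity, the word ``good'' can be dropped. After shortening $\Sigma_*$ slightly and shifting time, this contradicts Lemma \ref{noarc}.
\end{proof}

\section{Geometry of the frozen front}\label{sec-frozen}

In this section the time is fixed and omitted, and $U\subset\cC$ is admissible. We write
\[
\Gamma:=\partial U,\qquad K:=\cC\setminus U,\qquad\rho:=\dist(\cdot,U),\qquad\beta:=\int_\Gamma s.
\]
Once the upper end is added to $K$ as a point, $K$ is a finite union of disjoint closed discs. Integrating the derivative of the tangent angle along the boundary of a component $K'$ gives
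\begin{equation}\label{turn}
\int_{\partial K'}\kappa=
\begin{cases}
0 & \text{if $K'$ is the unbounded component,}\\
-2\pi & \text{otherwise.}
\end{cases}
\end{equation}
The curvature of $\Gamma$ seen from $K$ is $k:=-\kappa$. By \eqref{a},
\begin{equation}\label{sk}
s\ge d\,k_+-M.
\end{equation}

A \emph{normal segment} is a shortest segment from a point $x\in K$, its origin, to a point of $\Gamma$, called a \emph{foot} of $x$. Any point of a normal segment other than its origin has only one foot. Consequently,
\begin{equation}\label{nocross}
\begin{gathered}
\text{normal segments with the same foot are nested, and normal}\\
\text{segments with different feet can meet only at a common origin.}
\end{gathered}
\end{equation}
We will use twice the following form of the Knaster--Kuratowski--Mazurkiewicz (KKM) lemma. Let the boundary of a closed topological disc be divided into three arcs. If three closed sets cover the disc and the $i$-th set contains the $i$-th arc, then the three sets have a common point.

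\subsection{Thin pockets burn}

A \emph{gate} is the union of two normal segments with the same origin and different feet. A \emph{pocket} is a compact topological disc $P\subset K$ bounded by a gate and an arc $A\subset\Gamma$. Its \emph{angle} $\theta\in(0,2\pi)$ is its interior angle at the origin of the gate. The gate meets $\Gamma$ orthogonally, so the Gauss--Bonnet formula gives $\int_Ak=\theta$.

\begin{lemma}\label{pocket}
Let $0<r\le d/(32M)$, and let $P$ be a pocket on which $\rho\le r$. Then
\[
\int_As\ge\frac{d\,\theta}{4\pi}.
\]
If the length of $A$ exceeds $4r$, then $\int_As\ge d/2$. The bound $\int_{\partial K'}s\ge d/2$ also holds for each component $K'$ of $K$ on which $\rho\le r$.
\end{lemma}

\begin{proof}
Lift $P$ to the plane. Let $\ell$ be the length of $A$ and $\ell_0$ the length of its chord, so that $\ell_0\le r\min\{\theta,2\}$.

If $\ell\le2\ell_0$, then $\ell\le4r$, and \eqref{sk} gives $\int_As\ge d\theta-2Mr\theta\ge d\theta/2$. It remains to show that $\int_As\ge d/2$ when $\ell>2\ell_0$.

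Suppose that $2\ell_0<\ell\le16r$. The tangent to $A$ cannot stay within $\pi/3$ of a fixed direction, so $\int_A|k|\ge2\pi/3$. As $\int_Ak>0$, we get $\int_Ak_+\ge\pi/3$. Hence $\int_As\ge d\pi/3-16Mr\ge d/2$.

Suppose that $\ell>16r$. Divide $A$ into consecutive arcs $A_1,\dots,A_4$ of equal length. By \eqref{nocross}, each point of $P$ has a foot on $A$, and its normal segments with feet on $A$ lie in $P$. Consider the three sets of points of $P$ that have a foot on $A_1\cup A_4$, on $A_2$, and on $A_3$. They are closed, and the first one contains the gate. By the KKM lemma, some point of $P$ has feet on both $A_1$ and $A_3$, or on both $A_2$ and $A_4$. The corresponding gate cuts off a pocket $P'\subset P$ whose arc has length in $[\ell/4,3\ell/4]$. By iteration we reach a pocket whose arc has length in $(4r,16r]$, and the previous case applies to it.

Finally, a maximum point of $\rho$ on $K'$ has at least two feet. A gate from this point splits $K'$ into two pockets whose angles add up to $2\pi$.
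\end{proof}

\subsection{Attraction of the fresh gas}

For $r>0$, the part of the front seen from the distance $r$ is
\[
\Gamma_r:=\{y\in\Gamma:\rho(y+r\nu(y))=r\}.
\]
Let $F_r$ be the union of $\{\rho\ge r\}$ and of the segments $[y,y+r\nu(y)]$, $y\in\Gamma_r$. The next lemma is essentially classical \cite{Har64}, and we prove it in Appendix \ref{app-parallel}.

\begin{lemma}\label{parallel}
For almost every $r\in(0,1/4)$, each point of $\{\rho=r\}$ has one foot, except for finitely many points that have two. The gates from these points form the relative boundary of $F_r$ in $K$. The set $K\setminus F_r$ lies on exactly one side of each gate, and the angle on that side is less than $\pi$. Moreover $1+r\kappa>0$ on $\Gamma_r$.
\end{lemma}

We denote by $y(x)$ the foot of $x$ when it is unique. The integrand below is the rate at which a fresh particle moves away from the nearest burnt particle.

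\begin{lemma}\label{attract}
There is $0<r_0\le\min\{1/4,d/(32M)\}$, independent of $U$ and of the time, such that for almost every $r\in(0,r_0)$,
\[
\int_{\{\rho=r\}}\big(V(x)-V(y(x))\big)\cdot\nu(y(x))\le-\frac r{2m}\,L(r)+C\beta,
\]
where $L(r)$ is the length of $\{\rho=r\}$.
\end{lemma}

\begin{proof}
Let $r\le d/(32M)$ be as in Lemma \ref{parallel}.

\medskip
{\bf 1.} {\it The total curvature of $\Gamma_r$.} We claim that
\begin{equation}\label{totalcurv}
\int_{\Gamma_r}\kappa\le\frac{4\pi}d\,\beta.
\end{equation}
The components of $K$ on which $\rho<r$ do not meet $\Gamma_r$, and we ignore them. Cut the others along the gates of Lemma \ref{parallel}, and let $P$ range over the closures of the parts outside $F_r$. Each $P$ is a compact disc on which $\rho\le r$. It is bounded by arcs of $\Gamma$ and by $j\ge1$ gates, with angles $\theta_i<\pi$. By \eqref{turn} and the Gauss--Bonnet formula,
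\[
\int_{\Gamma_r}\kappa\le\sum_P\int_{\partial P\cap\Gamma}k,\qquad\int_{\partial P\cap\Gamma}k=2\pi-\sum_{i=1}^j(2\pi-\theta_i).
\]
The last quantity is negative if $j\ge2$. If $j=1$, then $P$ is a pocket and this quantity is at most $\frac{4\pi}d\int_{\partial P\cap\Gamma}s$ by Lemma \ref{pocket}. This proves \eqref{totalcurv}.

\medskip
{\bf 2.} {\it The mean strain.} We parametrize $\{\rho=r\}$ by $y+r\nu(y)$, so that $L:=L(r)=\int_{\Gamma_r}(1+r\kappa)$. Let $\ell$ be the length of $\Gamma_r$. By \eqref{sk}, $\int_{\Gamma_r}k_+\le(M\ell+\beta)/d$. It follows that $\ell\le2L+\beta$, and then, with \eqref{totalcurv}, that $\int_{\Gamma_r}|\kappa|\le C(L+\beta)$. Since $a\le d\kappa+s$,
\[
\int_{\Gamma_r}a\,(1+r\kappa)\le d\int_{\Gamma_r}\kappa+\beta+rM\int_{\Gamma_r}|\kappa|\le C\beta+CrL.
\]
Finally, $(V(y+r\nu)-V(y))\cdot\nu\le\frac rm(a-1)+Cr^2$. The integral in the statement is thus at most $-\frac rmL+Cr^2L+Cr\beta$, and it suffices to take $r_0$ small.
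\end{proof}

\subsection{Counting the slack filaments}

With $\delta$ and $T$ from Proposition \ref{slack}, define $\eta,\sigma,R>0$ by
\[
4d+2\eta=\sqrt{16d^2+\delta^2/4},\qquad\sigma=\min\{r_0/4,\eta/100\},\qquad R=3C_0T+6.
\]
Note that $100\sigma\le\eta\le\delta/4\le b/4$. The \emph{layer} is the set
\[
\cL:=\{\sigma<\rho<4\sigma\},
\]
and $|\cL|$ is its area.

\begin{definition}
A point $x\in\cC$ is a \emph{defect} if the ball $B(x,R)$ meets $U$ and contains either a whole component of $K$, or a $\delta$-slack path lying in $K$.
\end{definition}

\begin{lemma}\label{count}
A family of defects with mutual distances at least $1$ has at most $C(\beta+|\cL|)$ members.
\end{lemma}

\begin{proof}
Call $z\in K$ a \emph{branch point} if $\rho(z)\le2\sigma$ and if $z$ has three feet that divide the boundary of its component into three arcs, each longer than $12\sigma$. For each branch point we choose three such feet, and we call the union of the three normal segments its tripod.

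\medskip
{\bf 1.} {\it There are at most $C(\beta+|\cL|)$ branch points.} Take $N\ge1$ branch points in one component of $K$. Their tripods are disjoint by \eqref{nocross}. They cut the component into $2N+1$ regions, and each tripod borders three of them. If $N_1$ regions border a single tripod, then $3N\ge N_1+2(2N+1-N_1)$, that is, $N_1\ge N+2$. At most one region is unbounded. We thus get at least $N$ pockets, with disjoint interiors and with arcs longer than $12\sigma$.

If $\rho\le3\sigma$ on such a pocket, its arc contributes at least $d/2$ to $\beta$ by Lemma \ref{pocket}. Otherwise the pocket contains a point where $\rho=3\sigma$. Since $\rho\le2\sigma$ on its boundary, it then contains a disc of radius $\sigma$ that lies in $\cL$. The claim follows.

\medskip
{\bf 2.} {\it Reduction.} By Step 1, the measure
\[
\mu(S):=\int_{\Gamma\cap S}s+|\cL\cap S|+\#\{\text{branch points in }S\}
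\]
has total mass at most $C(\beta+|\cL|)$. The balls of radius $R+1$ around the given defects have bounded overlap. It is thus enough to prove that $\mu(B(x,R+1))\ge c$ for each defect $x$.

This is true if $\rho=2\sigma$ at some point of $B(x,R+\frac12)$, because the disc of radius $\sigma$ around that point lies in $\cL$. As the ball meets $U$, we may then assume that
\begin{equation}\label{thin}
\rho<2\sigma\quad\text{on }B(x,R+\tfrac12).
\end{equation}
If $B(x,R)$ contains a component of $K$, we conclude by Lemma \ref{pocket}. So let $K\cap B(x,R)$ contain a $\delta$-slack path, from $x_1$ to $x_2$.

We identify $B(x_1,\frac12)$ with a planar disc. Let $y_1,y_2$ be feet of $x_1,x_2$. They are joined by rectifiable paths in $K\cap B(x_1,2b)$. Let $\gamma$ be such a path whose length is within $\sigma$ of the infimum. It meets the perpendicular bisector of $[x_1,x_2]$ at some point $q$. Let $e$ be a unit vector orthogonal to $x_2-x_1$ with $(q-x_1)\cdot e\ge0$, and set
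\[
o:=q+4d\,e,\qquad\cD:=B(o,4d+\eta)\cap B(x_1,\tfrac12).
\]
The first of these balls is taken in the plane. Then $q\in\cD$, and $|x_i-o|\ge4d+2\eta$ for $i=1,2$. Hence
\begin{equation}\label{far}
\dist(x_i,\cD)\ge\eta\ge100\sigma,\qquad i=1,2.
\end{equation}
Let $Q$ be the path component of $q$ in $K\cap\cD$. It is relatively open and closed in $K\cap\cD$.

\medskip
{\bf 3.} {\it The case $Q\subset B(q,10b)$.} For $o'\in B(o,\eta/2)$, let $y$ be a point of $\overline Q$ nearest to $o'$, and $l:=|y-o'|\in[3d,5d]$. We have $|y-o|<|q-o'|+\eta/2<4d+\eta$, so $y\in Q$. Thus $y$ locally minimizes the distance to $o'$ on $K$. It follows that
\[
y\in\Gamma,\qquad o'=y-l\,\nu(y),\qquad1-l\,\kappa(y)\ge0.
\]
Also $|y-o'+4de|\le11b$, so that $|\nu(y)+e|\le6b/d$. By slackness, the mean value theorem and \eqref{a}, we have $a(\cdot,-e)\ge3/4$ at some point of $[x_1,x_2]$. This point is within $13b$ of $y$. Hence \eqref{b} gives $a(y,\nu(y))\ge1/2\ge d/l$, and
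\[
s(y)\ge\frac dl\,\big(1-l\kappa(y)\big)\ge\frac15\,\big|1-l\kappa(y)\big|.
\]
The map $(y,l)\mapsto y-l\nu(y)$ has Jacobian $|1-l\kappa|$, and the images of the above pairs cover $B(o,\eta/2)$. The area formula gives
\[
\frac{\pi\eta^2}4\le10\,d\int_{\Gamma\cap B(x_1,13b)}s,
\]
which is the desired bound.

\medskip
{\bf 4.} {\it The other case.} There is now a path in $K\cap\cD$ from $q$ to a point $x_3$ with $|x_3-q|=10b$. Extend it by a normal segment to a path $\gamma'$ from $q$ to a foot $y_3$ of $x_3$. By \eqref{thin} and \eqref{far},
\begin{equation}\label{far2}
\dist(\gamma',\{x_1,x_2\})\ge98\sigma,\qquad\dist(y_3,\gamma)\ge5b.
\end{equation}
We will find a branch point near $\gamma$, which will end the proof.

The points $y_1,y_2,y_3$ are distinct and lie on the boundary of one component $K'$ of $K$. They divide it into three closed arcs. Add the upper end to $K'$ if it is unbounded, and apply the KKM lemma to the closures of the sets of points that have a foot on each arc. We get a common point $z$. If $z\in K'$, let $Y$ be the union of three normal segments from $z$, one to each arc. If $z$ is the upper end, choose a half-cylinder in $K'\cap\{\rho>1\}$, and let $Y$ be its union with three normal segments that start in it, one to each arc. In both cases $Y$ is path connected and meets the three arcs. Since $K'$ is a disc,
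\begin{equation}\label{meets}
\text{every path in $K'$ that joins two of the points $y_i$ meets $Y$.}
\end{equation}
In particular $\gamma$ meets one of the three segments. By \eqref{thin}, this segment is shorter than $2\sigma$. Hence $z\in K'$, $\rho(z)<2\sigma$, and $\dist(z,\gamma)<2\sigma$.

We claim that $|z-y_i|>14\sigma$ for $i=1,2,3$. For $i=3$ this follows from \eqref{far2}. Suppose that it fails for $i=1$ or $2$. Then $Y\subset B(x_i,18\sigma)\subset B(x_1,2b)$, and $Y$ misses $\gamma'$. Apply \eqref{meets} to the two paths formed by $\gamma'$ and the part of $\gamma$ before or after $q$. We find that $\gamma$ meets $Y$ both before and after $q$. The part of $\gamma$ in between has length at least $2(\delta/2-18\sigma)\ge364\sigma$. It can be replaced by a path in $Y$ of length at most $4\sigma$, which contradicts the choice of $\gamma$.

Each of the three feet in $Y$ is therefore at distance more than $12\sigma$ from $y_1$, $y_2$ and $y_3$. So these feet are distinct, and each of the three arcs between them contains one of the points $y_i$ and is longer than $12\sigma$. Thus $z$ is a branch point, and it lies in $B(x,R+1)$.
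\end{proof}

\section{Existence of an effective burning velocity}\label{sec-existence}

\subsection{The burning rate controls the width}

We now let the front move. In the next lemma, $U_t$ and $\beta$ are given by Lemma \ref{fronts}, and $K_t$, $\rho(\cdot,t)$, $\cL_t$ are the objects of Section \ref{sec-frozen} built on $U_t$.

\begin{lemma}\label{layer}
Let $p$ be rational and $0<t_0<t_1$. Then
\[
\int_{t_0}^{t_1}\big(\beta(t)+|\cL_t|\big)\dif t\le C\,W\,\big(\cB(t_0,t_1)+1+h(t_0)+h(t_1)\big).
\]
\end{lemma}

\begin{proof}
Let $X(t)=\Phi_{t_0,t}(x)$ be a trajectory and $\varrho(t):=\rho(X(t),t)$. If $y$ is a point of $\overline{U_t}$ nearest to $X(t)$, Lemma \ref{fronts}\ref{f2} gives
\[
\varrho(t')\le\dist\big(X(t'),\Phi_{t,t'}(y)\big)\qquad\text{for }t'\ge t.
\]
Hence $e^{-t\|DV\|_\infty}\varrho(t)$ is nonincreasing, and $\varrho'\le(V(X,t)-V(y,t))\cdot\nu(y)$ for almost every $t$ with $\varrho(t)>0$. Let $\psi(r):=\min\{(4\sigma-r)_+,3\sigma\}$. Then $\psi(\varrho(t))+Ct$ is nondecreasing, so that
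\[
\psi(\varrho(t_1))-\psi(\varrho(t_0))\ge-\int_{t_0}^{t_1}\mathbf 1_{\{\sigma<\varrho<4\sigma\}}\,\varrho'\dif t.
\]
Both sides vanish for $x$ outside a bounded set. We integrate in $x$ and use the preservation of area, the coarea formula and Lemma \ref{attract}. This gives
\begin{equation}\label{layer1}
\int_\cC\big[\psi(\varrho(t_1))-\psi(\varrho(t_0))\big]\dif x\ge\int_{t_0}^{t_1}\Big(\frac\sigma{2m}|\cL_t|-C\beta(t)\Big)\dif t.
\end{equation}

Let $l_0:=-1-w_{\max}(t_0)$ and $l_1:=3-w_{\min}(t_1)$. By Lemma \ref{fronts}\ref{f1}, the left side of \eqref{layer1} is at most $3\sigma$ times
\[
\int_\cC\big[\mathbf 1_{\{p\cdot X(t_1)<l_1\}}-\mathbf 1_{\{p\cdot x<l_0\}}\big]\dif x=W\Big(l_1-l_0-\int_{t_0}^{t_1}\overline V\cdot p\dif t\Big).
\]
Here we used that the flux of $V$ through each circle $\{p\cdot x=l\}$ equals $W\,\overline V\cdot p$. The last parenthesis is at most $\cB(t_0,t_1)+4+h(t_0)+h(t_1)$. We conclude with Lemma \ref{fronts}\ref{f4}.
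\end{proof}

Here is the central estimate.

\begin{proposition}\label{master}
For every unit vector $p$, every $t_0\ge0$ and every $t_1\ge t_0+T$,
\[
\int_{t_0+T}^{t_1}\big(1+h(t)\big)\dif t\le C\,\big(\cB(t_0,t_1)+1+h(t_0)+h(t_1)\big).
\]
\end{proposition}

\begin{proof}
Both sides are continuous in $(p,t_0,t_1)$ by Theorem \ref{wp}. We may thus assume that $p$ is rational and $t_0>0$. Fix $t\in(t_0+T,t_1)$ at which Lemma \ref{fronts}\ref{f3} holds. The band
\[
\{-w_{\max}(t)\le p\cdot x\le1-w_{\min}(t)\}\subset\cC
\]
has area $W(1+h(t))$. It contains $N\ge W(1+h(t))/\pi$ points with mutual distances at least $1$. Let $x$ be one of them. We claim that either $x$ is a defect at time $t$, or it is a defect at a set of times in $[t-T,t]$ of measure at least $\delta$.

Let $t'\in[t-T,t]$. By periodicity, $w(\cdot,t')$ has a minimum point within distance $1$ of $x-(C_0T+4)p$. At this point $G(\cdot,t')\le-2$, by \eqref{lip}. So $B(x,R)$ meets $U_{t'}$. Likewise, $w(\cdot,t)$ has a maximum point $y$ within distance $1$ of $x+3p$. There $G(y,t)\ge2$, so $y\in K_t$.

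If the component of $y$ in $K_t$ lies in $B(y,1+2C_0T)$, then $x$ is a defect at time $t$. Otherwise $K_t$ contains a path from $y$ that stays in the closure of this ball and ends at distance $1+2C_0T$ from $y$. By Lemma \ref{fronts}\ref{f2}, its image under $\Phi_{t,t'}$ lies in $K_{t'}\cap B(x,R)$ for all $t'\in[t-T,t]$. For $t'=t-T$, a lift of this image has diameter at least $1$. Proposition \ref{slack} now proves the claim.

We sum over the $N$ points and apply Lemma \ref{count} at time $t$ and at almost every $t'$. This yields
\[
W\big(1+h(t)\big)\le C\big(\beta(t)+|\cL_t|\big)+C\int_{t-T}^t\big(\beta(t')+|\cL_{t'}|\big)\dif t'.
\]
It remains to integrate in $t$, use Lemma \ref{layer}, and divide by $W$.
\end{proof}

\subsection{The case of a general time dependence}

\begin{theorem}\label{thm-width}
Assume \ref{A1}--\ref{A2} and let $d,m>0$. There are $C,c>0$ such that, for all $p\in\R^2$, $x\in\R^2$ and $t\ge0$,
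\begin{gather}
\osc_{y\in\R^2}\big(G^p(y,t)-p\cdot y\big)\le C\,|p|,\label{width}\\
G^p(x,t)\le p\cdot\Big(x-\int_0^t\overline V(\tau)\dif\tau\Big)+(C-c\,t)\,|p|.\label{noquench}
\end{gather}
\end{theorem}

\begin{proof}
By homogeneity we take $|p|=1$. The function $h$ is continuous and $h(0)=0$. Suppose that it reaches a value $H\ge1$ for the first time at $t_1$. By \eqref{lip}, $h(t)\ge H-2C_0(t_1-t)$ for $t\le t_1$. Hence $t_0:=t_1-H/(4C_0)$ is positive and $H/2\le h\le H$ on $[t_0,t_1]$. Again by \eqref{lip},
\[
\cB(t_0,t_1)\le h(t_0)+2C_0(t_1-t_0)\le\tfrac32H.
\]
Either $H\le4C_0T$, or Proposition \ref{master} gives
\[
\Big(\frac H{4C_0}-T\Big)\frac H2\le C\,H.
\]
In both cases $H$ is bounded, which proves \eqref{width}.

Proposition \ref{master} with $t_0=0$ now gives $\cB(0,t)\ge c\,t-C$ for $t\ge T$. Together with \eqref{width}, this is \eqref{noquench}. For $t\le T$ we use \eqref{lip} instead.
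\end{proof}

\subsection{The case of steady and time-periodic flows}

Under \ref{A3}, we denote by $\langle V\rangle$ the mean of $V$ in space and time.

\begin{theorem}\label{thm-speed}
Assume \ref{A1}--\ref{A3} and let $d,m>0$. There are constants $C,c>0$ and a continuous, positively $1$-homogeneous function $\overline H$ on $\R^2$ such that
\begin{equation}\label{speed}
\big|G^p(x,t)-p\cdot x+\overline H(p)\,t\big|\le C\,|p|
\end{equation}
for all $p\in\R^2$, $x\in\R^2$ and $t\ge0$. Moreover,
\[
\overline H(p)\ge\langle V\rangle\cdot p+c\,|p|.
\]
\end{theorem}

\begin{proof}
By comparison and \ref{A3}, the sequence $w_{\max}(jT_0)$ is subadditive and the sequence $w_{\min}(jT_0)$ is superadditive. By \eqref{width}, their quotients by $jT_0$ have the same finite limit, which we call $-\overline H(p)$. Fekete's lemma also gives
\[
w_{\min}(jT_0)\le-\overline H(p)\,jT_0\le w_{\max}(jT_0).
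\]
With \eqref{width} and \eqref{lip}, this proves \eqref{speed}. In particular, $\overline H$ is the locally uniform limit of the continuous homogeneous functions $p\mapsto-G^p(0,t)/t$. The lower bound follows from \eqref{noquench}.
\end{proof}

\begin{remark}
\begin{enumerate}[label={\rm (\roman*)}]
\item Suppose that $V$ is a stationary ergodic process in time whose realizations satisfy \ref{A1}--\ref{A2} with deterministic bounds. Kingman's subadditive theorem applies to $w_{\max}$. By \eqref{width}, $w/t$ then converges almost surely, uniformly in $x$, to a deterministic constant.
\item The results extend to $m=0$. Indeed, if $m'>0$ and $m'\|DV\|_\infty\le1$, then $(1-2d\kappa+m'\nu\cdot DV\nu)_+\le2(1-d\kappa)_+$. So Lemma \ref{fronts} holds for the speed built on $(2d,m')$, with a factor $2$ in \ref{f4}, and the rest of the proof can be run with this speed.
\end{enumerate}
\end{remark}

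\section{Homogenization}\label{sec-homog}

Let $V^\varepsilon(x,t):=V(x/\varepsilon,t/\varepsilon)$. As is done for the curvature coefficient in \cite{AN}, we let the Markstein lengths depend on the period, and we consider
\begin{equation}\label{Geps}
G^\varepsilon_t+V^\varepsilon\cdot DG^\varepsilon+\left(1-d_\varepsilon\,\kappa+m_\varepsilon\,\nu\cdot DV^\varepsilon\nu\right)_+|DG^\varepsilon|=0,\qquad G^\varepsilon(\cdot,0)=G_0.
\end{equation}

\subsection{Main convergence result}

\begin{theorem}\label{thm-homog}
Assume \ref{A1}--\ref{A3}, and let $d_\varepsilon/\varepsilon\to d$ and $m_\varepsilon/\varepsilon\to m$ in $(0,+\infty)$ as $\varepsilon\downarrow0$. Let $G_0$ be bounded and uniformly continuous. Then $G^\varepsilon$ converges locally uniformly on $\R^2\times[0,+\infty)$ to the viscosity solution of
\begin{equation}\label{eff}
G^0_t+\overline H(DG^0)=0,\qquad G^0(\cdot,0)=G_0,
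\end{equation}
where $\overline H$ is given by Theorem \ref{thm-speed} for the pair $(d,m)$.
\end{theorem}

\subsection{Proof}

The perturbed test function method is delicate for curvature operators, see \cite{CM14,GLXY24}. We avoid it by viewing the evolution over a long microscopic time as a monotone scheme, in the spirit of \cite{BS91}.

We have $|G^\varepsilon|\le\|G_0\|_\infty$. Let $G^*$ and $G_*$ be the upper and lower half-relaxed limits of $G^\varepsilon$. If $\phi$ is a smooth approximation of $G_0$ with bounded derivatives, the functions $\phi\pm(\|\phi-G_0\|_\infty+C_\phi t)$ are barriers for all small $\varepsilon$. Hence $G^*=G_*=G_0$ at $t=0$.

Let $G^*-\varphi$ have a strict global maximum, equal to $0$, at $(x_0,t_0)$ with $t_0>0$. We may assume that $\varphi$ is smooth with bounded derivatives, and that $\varphi\ge\|G_0\|_\infty+1$ outside a compact set. Along a sequence $\varepsilon\downarrow0$, the functions $G^\varepsilon-\varphi$ have global maximum points $(x_\varepsilon,t_\varepsilon)\to(x_0,t_0)$. Fix $N\ge1$ and write
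\[
x_\varepsilon=\varepsilon(z_\varepsilon+y_\varepsilon),\qquad t_\varepsilon=\varepsilon(n_\varepsilon+\tau_\varepsilon),
\]
with $z_\varepsilon\in\Z^2$, $y_\varepsilon\in[0,1)^2$, $n_\varepsilon\in T_0\Z$ and $\tau_\varepsilon\in[N,N+T_0)$. We may assume that $(y_\varepsilon,\tau_\varepsilon)\to(y_0,\tau_0)$. The function
\[
u^\varepsilon(y,\tau):=\varepsilon^{-1}\big[G^\varepsilon\big(\varepsilon(z_\varepsilon+y),\varepsilon(n_\varepsilon+\tau)\big)-G^\varepsilon(x_\varepsilon,t_\varepsilon)\big]
\]
solves \eqref{G} with the parameters $(d_\varepsilon/\varepsilon,m_\varepsilon/\varepsilon)$. It vanishes at $(y_\varepsilon,\tau_\varepsilon)$, and
\[
u^\varepsilon(y,0)\le\varepsilon^{-1}\big[\varphi\big(\varepsilon(z_\varepsilon+y),\varepsilon n_\varepsilon\big)-\varphi(x_\varepsilon,t_\varepsilon)\big].
\]
The right sides are equi-Lipschitz. They converge locally uniformly to $p\cdot(y-y_0)-\tau_0\,\varphi_t(x_0,t_0)$, where $p:=D\varphi(x_0,t_0)$. Theorem \ref{wp} and \eqref{speed} give
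\[
0\le G^p(y_0,\tau_0)-p\cdot y_0-\tau_0\,\varphi_t(x_0,t_0)\le C|p|-\tau_0\big(\overline H(p)+\varphi_t(x_0,t_0)\big).
\]
We divide by $\tau_0\ge N$ and let $N\to+\infty$. Thus $G^*$ is a subsolution of \eqref{eff}. In the same way, $G_*$ is a supersolution. Since $\overline H$ is continuous, the comparison principle for \eqref{eff} gives $G^*=G_*=G^0$. \qed

\section{Concluding remarks}\label{sec-concl}

Let us illustrate the results on the cellular flow
\[
V=A\,(-\sin x_1\cos x_2,\ \cos x_1\sin x_2),
\]
which enters our framework after rescaling. For $d=0$ and a range of values of $(m,A)$, the width of the front grows linearly and there is no effective burning velocity \cite{Cap26}. For all $d,m,A>0$, Theorem \ref{thm-speed} gives a bounded width and a positive effective burning velocity in every direction. The limits $d\downarrow0$ and $t\to+\infty$ therefore do not commute. Since our proof does not use streamlines, it also covers the oscillating cellular flows of \cite{LX21}, once curvature and the cutoff are included in the model.

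Three problems remain open. First, the constant $\delta$ in Proposition \ref{slack} comes from compactness, so we have no quantitative lower bound on $\overline H$ as $A\to+\infty$. Second, the cutoff is essential for us, since it ensures that burnt particles stay burnt. We do not know whether an effective velocity always exists without it, and the computations of \cite{LXY13} suggest that it could then vanish. Third, for $m<0$ a quenched front is compressed instead of stretched, and the argument of Lemma \ref{attract} gives the wrong sign.

\appendix

\section{Technical proofs}

\subsection{Proof of Lemma \ref{smooth}}\label{app-smooth}

For large $n$ and $n'$, let
\[
u(x,t):=p\cdot x+\sup_{y\in\R^2,\ 0\le\tau\le t_1+1}\big\{w(y,\tau)-n|x-y|^2-n'|t-\tau|^2\big\}.
\]
For $t$ in a neighborhood of $[t_0,t_1]$, this function is Lipschitz and semiconvex in $(x,t)$, and it is uniformly close to $G$. Moreover $u-p\cdot x$ is periodic. At the maximizers, $n|x-y|^2$ and $|t-\tau|$ tend to $0$ uniformly as $n,n'\to+\infty$.

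At almost every $(x,t)$, the function $u$ has a second order expansion, which is a superjet of $G$ at a maximizer $(y,\tau)$. There $|Du|\le1+2n|x-y|$. Let $\varpi$ be a modulus of continuity of $V$ and $DV$ in time. Replacing $(y,\tau)$ by $(x,t)$ in the subsolution inequality costs at most
\[
C\big(|x-y|+\varpi(|t-\tau|)\big)\big(1+2n|x-y|\big).
\]
Given $\zeta'>0$, we choose $n$ and then $n'$ so large that $|u-G|\le\zeta'$ and
\begin{equation}\label{ae}
u_t+V\cdot Du+f(x,t,Du,D^2u)\le\zeta'\quad\text{almost everywhere.}
\end{equation}
Since $\Div V=0$, an integration over $\T^2\times[t_0,t_1]$ gives
\[
\iint f(x,t,Du,D^2u)\le\cB(t_0,t_1)+(2+t_1)\,\zeta'.
\]

Let $u_j$ be mollifications of $u$ in $(x,t)$. Their derivatives up to order two converge almost everywhere to the pointwise derivatives of $u$. As $Du_j$ is bounded and $D^2u_j\ge-2nI$, the functions $f(x,t,Du_j,D^2u_j)$ are uniformly bounded. They converge almost everywhere to $f(x,t,Du,D^2u)$. This is clear where $Du\ne0$. On $\{Du=0\}$ it holds because $D^2u=0$ almost everywhere on this set and $0\le f\le M|\xi|+d|X|$. So the integrals converge.

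Finally, \eqref{ae} implies $u_t+V\cdot Du\le\zeta'$. Since $V$ is uniformly continuous and $Du$ is bounded, $(u_j)_t+V\cdot Du_j\le2\zeta'$ for large $j$. The function $g:=u_j-2\zeta't$ has the required properties if $\zeta'$ is small and $j$ is large. The last assertion of the lemma follows by letting $\zeta\downarrow0$ and $t_0\downarrow0$. \qed

\subsection{Proof of Lemma \ref{parallel}}\label{app-parallel}

We exclude three null sets of radii. Let $\rho(z)=r$ and let $y$ be a foot of $z$, so that $1+r\kappa(y)\ge0$.

If $1+r\kappa(y)=0$, then $\Gamma$ does not cross its osculating circle at $y$, and $1/r$ is a critical value of $k$. If $z$ has two normal segments in opposite directions, with feet $y$ and $y'$, then $2r$ is a critical value of $(y,y')\mapsto|y-y'|$ on $\Gamma\times\Gamma$. Both sets of radii are null by Sard's theorem. Lastly, the points with three or more feet are the centers of disjoint tripods, by \eqref{nocross}. There are countably many of them by Moore's triod theorem \cite{Moo28}.

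For any other $r$, each point $z$ of the compact set $\{\rho=r\}$ has one or two feet, and they are nondegenerate minima of the distance to $z$. If there is one foot $y$, the points near $z$ also have one foot, and $y$ is interior to $\Gamma_r$. If there are two feet $y_1,y_2$, then $\rho=\min\{\rho_1,\rho_2\}$ near $z$, where $\rho_i$ is smooth and the gradients $D\rho_i(z)=\nu(y_i)$ are linearly independent. Such points are isolated in $\{\rho=r\}$, so they are finite in number. As $\rho_2-r$ changes sign at $z$ along $\{\rho_1=r\}$, the set $\Gamma_r$ occupies exactly one side of $y_1$ in $\Gamma$, and likewise for $y_2$.

A point of $K$ where $\rho<r$ belongs to the closed set $F_r$ if and only if it has a foot in $\Gamma_r$, and this foot is then unique. The feet of nearby points are close to it. It follows that the relative boundary of $F_r$ consists of the gates $[z,y_1]\cup[z,y_2]$, with $F_r$ on exactly one side of each. The direction $\nu(y_1)+\nu(y_2)$ enters $\{\rho>r\}$ at $z$, and it lies on the side where the angle exceeds $\pi$. \qed

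\section{Main notations}

\begin{longtable}{p{85pt}p{255pt}}
$d$, $m$ & Markstein lengths for curvature and strain\\
$a$, $s$ & $1+m\,\nu\cdot DV\nu$ and the burning speed $(a-d\kappa)_+$\\
$\Phi_{t,t'}$ & flow map of $V$ from time $t$ to time $t'$\\
$w$, $h$ & $G^p-p\cdot x$ and its oscillation in $x$\\
$\cB(t_0,t_1)$ & amount of gas burnt between $t_0$ and $t_1$\\
$\cC$, $W$ & cylinder of a rational direction and its circumference\\
$U$, $K$, $\Gamma$ & burnt region, its complement, and the front\\
$\lambda$, $b$, $\delta$, $T$ & constants attached to slack paths in Section \ref{sec-lines}\\
$\beta$ & total burning rate $\int_\Gamma s$, or an upper bound for it\\
$\rho$, $\Gamma_r$ & distance to $U$, and part of $\Gamma$ seen from the distance $r$\\
$\cL$ & layer $\{\sigma<\rho<4\sigma\}$\\
$\overline H$ & effective burning velocity
\end{longtable}

\end{document}
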